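\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title{Generic Multilinear Multipliers Singular Along Arbitrary Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a proper subspace of $\Gamma=\{\xi_1+\dots+\xi_n=0\}\subset(\R^d)^n$, and let $\mathcal M_L$ be the class of symbols on $\Gamma$ with $|\partial^\alpha m(\xi)|\lesssim_\alpha\dist(\xi,L)^{-|\alpha|}$. For $1<p_1,\dots,p_{n-1}<\infty$ and $1/p=\sum 1/p_i$, put $\vartheta_i=\min(1/2,1/p_i')$ and $\vartheta_n=\min(1/2,1/p)$. Our main result is that every $m\in\mathcal M_L$ defines a bounded multiplier $L^{p_1}\times\dots\times L^{p_{n-1}}\to L^p$ provided
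\[
\dim V<\sum_{i=1}^n\vartheta_i\dim\pi_iV\qquad\text{for every nonzero subspace }V\subset L,
\]
and that this fails if the opposite strict inequality holds for some $V$. The same criterion governs mixed estimates in Wiener spaces. For $d=1$ we determine exactly which classes $\mathcal M_L$ have $L^p$ estimates. In particular, the rank condition $\dim L<n/2$ of Muscalu, Tao, and Thiele is necessary, and there is a symbol with the singularity of the trilinear Hilbert transform that has no $L^p$ estimates.
\end{abstract}

\section{Introduction}

Much of multilinear time-frequency analysis concerns multipliers that are smooth away from a linear subspace. A singular point gives the Coifman--Meyer operators, a singular line gives the bilinear Hilbert transform and its relatives \cite{GN,LT}, and a singular plane gives the trilinear Hilbert transform. One would like to know for which subspaces the size and smoothness of the symbol alone force H\"older-type estimates. To formulate the problem, fix $n\ge3$ and $d\ge1$, and write $e(t)=\exp(2\pi\sqrt{-1}\,t)$.

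\begin{definition}
Let $\Gamma=\{\xi\in(\R^d)^n:\xi_1+\dots+\xi_n=0\}$, with the measure $d\xi_1\cdots d\xi_{n-1}$, and let $\pi_i\xi=\xi_i$. For a subspace $L\subsetneq\Gamma$, the class $\mathcal M_L$ consists of all $m\in C^\infty(\Gamma\setminus L)$ such that
\begin{equation}\label{mik}
|\partial^\alpha m(\xi)|\le C_\alpha\dist(\xi,L)^{-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
For Schwartz functions $f_i$ on $\R^d$, set
\[
T_m(f_1,\dots,f_{n-1})(x)=\int_\Gamma m(\xi)\prod_{i<n}\hat f_i(\xi_i)\,e(-x\cdot\xi_n)\,d\xi .
\]
\end{definition}

\begin{definition}
For $i<n$, let $X_i$ be either $L^{p_i}(\R^d)$ with $1<p_i<\infty$, or the Wiener space $W_{p_i}(\R^d)$ with $2<p_i<\infty$ and norm $\|\hat f\|_{p_i'}$. Put $1/p=\sum_{i<n}1/p_i$. We study the estimate
\begin{equation}\label{est}
\|T_m(f_1,\dots,f_{n-1})\|_p\lesssim\prod_{i<n}\|f_i\|_{X_i}.
\end{equation}
It is called an $L^p$ estimate if all the $X_i$ are Lebesgue spaces, and a mixed estimate otherwise. Its weights are
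\[
\vartheta_i=\min\Big(\frac12,\frac1{p_i'}\Big)\ \text{ if }X_i=L^{p_i},\qquad
\vartheta_i=\frac1{p_i'}\ \text{ if }X_i=W_{p_i},\qquad
\vartheta_n=\min\Big(\frac12,\frac1p\Big).
\]
\end{definition}

When $d=1$, a $k$-dimensional subspace $L$ is \emph{non-degenerate} if any $k$ of the $n$ coordinates parametrize it. The basic result in the subject is due to Muscalu, Tao, and Thiele \cite{MTT}. We quote it for finite exponents.

\begin{theorem}[\cite{MTT}]\label{mtt}
Let $d=1$, and let $L$ be non-degenerate of dimension $k<n/2$. Put $1/p_n=1-1/p$. Every $m\in\mathcal M_L$ satisfies the $L^p$ estimate \eqref{est} provided $\sum_{i\in R}1/p_i<(n-2k+\#R)/2$ for all nonempty $R\subset\{1,\dots,n\}$.
\end{theorem}

This leaves two questions. The first is whether the condition $k<n/2$ is needed. Muscalu \cite{M} found unbounded symbols for certain non-degenerate hyperplanes when there are at least four inputs. Kesler \cite{K2} did so for rational non-degenerate hyperplanes with at least five inputs, and for special subspaces with $k\ge n/2+1$. As far as we know, the critical dimension $k=n/2$ was open. Its first instance is the singular plane of the trilinear Hilbert transform, an operator that has itself been shown to be bounded in the recent preprints \cite{OAI,Hu}.

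The second question is what happens for other subspaces. For $n=3$ and $L=\R(1,-1,0)$, Kesler \cite{K1} constructed a symbol with no $L^p$ estimates. He also proved that every symbol in this class maps $W_{p_1}\times L^{p_2}$ to $L^p$ when $p_1>2$ and $p>1$. In \cite{K3} he obtained $L^p$ estimates for some semi-degenerate symbols. For $d\ge2$, Demeter, Pramanik, and Thiele \cite{DPT} proved local $L^2$ estimates when $\dim L<nd/2$, under non-degeneracy assumptions.

We answer both questions with a single dimension condition. There are three main theorems.

\begin{theorem}\label{crit}
Suppose that $L$ has a subspace $V\ne0$ such that each $\pi_iV$ is either $\{0\}$ or $\R^d$, and $2\dim V\ge\sum_i\dim\pi_iV$. Then some $m\in\mathcal M_L$ satisfies no $L^p$ estimates.
\end{theorem}

\begin{theorem}\label{nec}
If $\dim V>\sum_i\vartheta_i\dim\pi_iV$ for some subspace $V\subset L$, then \eqref{est} fails for some $m\in\mathcal M_L$.
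\end{theorem}

\begin{theorem}\label{suf}
Every $m\in\mathcal M_L$ satisfies \eqref{est} provided
\begin{equation}\label{cond}
\dim V<\sum_{i=1}^n\vartheta_i\dim\pi_iV\qquad\text{for every subspace }0\ne V\subset L .
\end{equation}
\end{theorem}

Theorems \ref{nec} and \ref{suf} give the range of $L^p$ and mixed estimates up to its boundary, for every $L$ and every $d$. We do not decide the cases of equality beyond those covered by Theorem \ref{crit}. On the line, however, that theorem applies to every $V$ with $2\dim V\ge\sum_i\dim\pi_iV$. Taking all $\vartheta_i=1/2$ in Theorem \ref{suf}, we obtain an exact dichotomy.

\begin{corollary}
Let $d=1$. If every subspace $0\ne V\subset L$ has more than $2\dim V$ coordinates that do not vanish identically, then every $m\in\mathcal M_L$ satisfies the $L^p$ estimate \eqref{est} whenever all $p_i\ge2$ and $p\le2$. Otherwise some $m\in\mathcal M_L$ satisfies no $L^p$ estimates.
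\end{corollary}

\begin{corollary}
Let $d\ge1$ and $\dim L\ge nd/2$. Then no $L^p$ estimate holds for all $m\in\mathcal M_L$.
\end{corollary}

For the second corollary take $V=L$. Use Theorem \ref{crit} if every $\pi_iL$ is $\R^d$, and Theorem \ref{nec} otherwise.

\emph{Remark:} Let $d=1$ and let $L$ be non-degenerate of dimension $k$. A $j$-dimensional subspace of $L$, $j\geq1$, vanishes on at most $k-j$ coordinates, so \eqref{cond} reduces to $k<\sum_i\vartheta_i$. For $L^p$ estimates this is the range in Theorem \ref{mtt}, which is therefore sharp up to its boundary. For the plane $\{\xi_1+2\xi_2+3\xi_3=0\}$ of the trilinear Hilbert transform, some symbol in $\mathcal M_L$ has no $L^p$ estimates. Yet all of them map $W_{p_1}\times L^{p_2}\times L^{p_3}$ to $L^p$ when $p_1>2$, $p_2,p_3\ge2$ and $p\le2$. For $L=\R(1,-1,0)$, condition \eqref{cond} recovers the mixed estimates of \cite{K1} for finite exponents.

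The starting point of this article is \cite{K1}, from which we take two ideas. The first is to test the operator on trains of wave packets whose frequency records their position. A translation-invariant symbol can then correct the phase separately at every place and every scale. It is well known that quadratic phases defeat absolute summation in wave packet models at the critical dimension. By letting the symbol couple packets at different positions, we realize this divergence with a true multiplier. The second idea is that the selected tiles above a point have essentially disjoint frequencies, so that their energy is controlled by $\|\hat f\|_1$. This gives the mixed estimates.

The main difficulty in Theorem \ref{suf} is that, for general $L$, trees can no longer be counted by choosing coordinates that parametrize $L$. We replace that step by a Brascamp--Lieb count which is valid at all scales simultaneously (Lemma \ref{count}). It rests on the fact that two points of $L$ can separate only by separating in several coordinates at once. The tree selection follows \cite{LT,MTT}, and the passage from local to global estimates follows the sparse domination arguments of \cite{BM,CDO}.

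\subsection{Organization}
In \S2 we prove Theorem \ref{crit}, and in \S3 we prove Theorem \ref{nec}. In \S4 we introduce tiles and discretize the operator, and \S5 contains the size and energy estimates. The counting lemma is proved in \S6 and applied to a localized model sum in \S7. We finish the proof of Theorem \ref{suf} in \S8.

\section{A Negative Result at the Critical Dimension}

In \S2 and \S3, $|\cdot|$ is the Euclidean norm. Fix $\psi\in\mathcal S(\R^d)$ and $\chi\in C^\infty(\R^{nd})$ such that $\hat\psi$ and $\chi$ take values in $[0,1]$, equal $1$ on $B(0,1/8)$, and vanish off $B(0,1/4)$.

We use the pigeonhole bound that a symmetric convex body $\mathcal K$, in a space spanned by a fixed lattice, contains $\gtrsim\operatorname{vol}\mathcal K$ lattice points. Indeed, some translate of the lattice meets $\frac12\mathcal K$ in that many points, and their differences lie in $\mathcal K$. The next lemma reduces both negative results to the construction of a sequence of symbols.

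\begin{lemma}\label{glue}
Let $L\ne0$. Let $m^J$, $J\ge1$, be compactly supported symbols satisfying \eqref{mik} uniformly in $J$, and let $f_i^J$ be Schwartz functions with compact spectra. Then there are $m\in\mathcal M_L$ and modulations $\tilde f_i^J$ of $f_i^J$ such that $|T_m(\tilde f_1^J,\dots,\tilde f_{n-1}^J)|=|T_{m^J}(f_1^J,\dots,f_{n-1}^J)|$ for all $J$.
\end{lemma}

\begin{proof}
Take $0\ne v\in L$ and $l<n$ with $v_l\ne0$. Choose $t_J$ so that the sets $t_Jv_l+(\pi_l\supp m^J\cup\supp\hat f_l^J)$ are $1$-separated. Put $m=\sum_Jm^J(\cdot-t_Jv)$ and $\tilde f_i^J(x)=e(t_Jv_i\cdot x)f_i^J(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $S=\{i:\pi_iV=\R^d\}$ and $k=\dim V$. Note that $\#S\ge2$. Let $c=(\#S-1)d-k$ be the codimension of $V$ in $\Gamma_S=\{\xi\in\Gamma:\xi_i=0\text{ for }i\notin S\}$. The hypothesis says that $c+d\le k$.

\medskip\noindent\emph{Construction.}
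Choose a linear map $B:\R^d\to V$ such that $B_i=\pi_iB$ is invertible for every $i\in S$. A generic $B$ will do, since each $\det\pi_iB$ is a nonzero polynomial in $B$. Fix $i_1\in S$. The vectors with an entry $u$ in some position $i_0\ne i_1$, the entry $-u$ in position $i_1$, and zeros elsewhere span $\Gamma$. Hence one of them, say $\gamma$, is not in $L$. Put $\rho=\frac1{10}\min(1,\dist(\gamma,L))$, so that $|u|\ge7\rho$.

Let $\epsilon$ be small and $K$ large, depending only on the data fixed so far. Given $J$, put $N=K^J$, and let $s$ range over $K,K^2,\dots,K^J$. Define
\begin{align*}
f_i(x)&=\sum_{\nu\in\Z^d:\ |B_i^{-1}\nu|\le N}e(\nu\cdot x)\,\psi(x-B_i^{-1}\nu)&&(i\in S),\\
f_i(x)&=\psi(\epsilon x/N)\sum_se(u\cdot x/s)&&(i=i_0\notin S),\\
f_i(x)&=\psi(\epsilon x/N)&&(\text{all other }i).
\end{align*}
Let $\kappa_i=\sqrt J$ in the second case, which occurs for at most one $i$, and let $\kappa_i=1$ otherwise. Using the Littlewood--Paley inequality in the second case, we get
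\begin{equation}\label{norms}
\|f_i\|_q\lesssim_q\kappa_iN^{d/q}\qquad(1<q<\infty,\ 1\le i\le n).
\end{equation}

For $a\in\Gamma_S$, write $y_i=B_i^{-1}a_i$ for $i\in S$, and $y=y_{i_1}$. Let
\[
Z_s=\big\{a\in\Gamma_S\cap\Z^{nd}:\ \dist(a,V)\le\tfrac1{50},\ \ |y_i|\le N\text{ and }|y_i-y|\le s\text{ for all }i\in S\big\}.
\]
These conditions define a symmetric convex body in $\Gamma_S$. For a small constant $\delta$, it contains all $Bx+v+w$ with $|x|\le N/2$, $v\in V\ominus B\R^d$, $|v|\le\delta s$, $w\in\Gamma_S\ominus V$, $|w|\le\delta$. Therefore
\begin{equation}\label{Zs}
\#Z_s\gtrsim N^ds^{k-d}.
\end{equation}
On the other hand, if $a\in Z_s$ and $i\in S$, then $a-By_i$ has length $O(s)$ and lies within $O(1)$ of $V\cap\ker\pi_i$. So each value of $a_i$ is taken by $O(s^{k-d})$ points of $Z_s$.

Let $\Pi$ be the orthogonal projection of $\Gamma$ onto $\Gamma\ominus V$. Define $m^J=\sum_s\sum_{a\in Z_s}m_{s,a}$, where
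\begin{align*}
m_{s,a}(\xi)&=s^{c+d-k}\,\chi(\xi-a)\,\chi\big(\Pi(s\xi-\gamma)/\rho\big)\,e(\Phi_{s,a}(\xi)),\\
\Phi_{s,a}(\xi)&=\sum_{i\in S}(\xi_i-a_i)\cdot(y_i-y)-\frac1s\sum_{i\notin S}y\cdot\gamma_i .
\end{align*}
On $\supp m_{s,a}$, the point $\xi-\gamma/s$ lies within $\rho/(4s)$ of $V$, so $\dist(\xi,L)\simeq1/s$. Also $\partial^\alpha m_{s,a}=O(s^{|\alpha|})$, and for fixed $s$ the supports are disjoint. Thus $m^J$ satisfies \eqref{mik} uniformly in $J$.

\medskip\noindent\emph{Lower bound for the form.}
We use the affine coordinates $\xi=\gamma/s+v+w+h$ on $\Gamma$, where $v\in V$, $w\in\Gamma_S\ominus V$, and $h\in\Gamma$ has $h_i=0$ for $i\in S\setminus\{i_1\}$. For $i\notin S$ we have $h_i=\xi_i-\gamma_i/s$. On $\supp m_{s,a}$ we have $|v-a|\lesssim1$, $|w|\lesssim1/s$, and $|h_i|\le\rho/(4s)$ for $i\notin S$. Only one term of each $\hat f_i$ is nonzero there:
\[
\hat f_i(\xi_i)=\hat\psi(\xi_i-a_i)\,e\big(-(\xi_i-a_i)\cdot y_i\big)\quad(i\in S),\qquad
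\hat f_i(\xi_i)=(N/\epsilon)^d\hat\psi(Nh_i/\epsilon)\quad(i\notin S).
\]
Since $\sum_i\xi_i=\sum_ia_i=0$, the phase of $m_{s,a}\prod_{i\le n}\hat f_i$ is
\begin{equation}\label{phase}
\Phi_{s,a}(\xi)-\sum_{i\in S}(\xi_i-a_i)\cdot y_i=y\cdot\sum_{i\notin S}h_i .
\end{equation}
Where the product is nonzero, this is at most $n\epsilon$ in absolute value. So the real part of the product is at least half of its modulus.

All the cutoffs equal $1$ when $|v-a|\le1/25$, $|w|\le\rho/(16s)$, and $|h_i|\le\epsilon/(8N)$ for $i\notin S$. Hence the real part of $\int m_{s,a}\prod\hat f_i$ is $\gtrsim s^{c+d-k}s^{-c}=s^{d-k}$. Write $T=T_{m^J}(f_1,\dots,f_{n-1})$. By \eqref{Zs}, every scale contributes $\gtrsim N^d$, and so $\operatorname{Re}\int Tf_n\gtrsim JN^d$. With \eqref{norms}, this gives
\begin{equation}\label{low}
\|T\|_q\gtrsim_qJ\kappa_n^{-1}N^{d/q}\qquad(1<q<\infty).
\end{equation}

\medskip\noindent\emph{The range $q\le1$.}
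Let $T_{s,a}=T_{m_{s,a}}(f_1,\dots,f_{n-1})$ and $T_s=\sum_aT_{s,a}$. If $n\in S$, the phase in the integral defining $T_{s,a}(x)$ is \eqref{phase} plus $(\xi_n-a_n)\cdot y_n-x\cdot\xi_n$. The amplitude is smooth at unit scale in $v$, and $\pi_nV=\R^d$. Integration by parts in $v$ yields
\[
|T_{s,a}(x)|\lesssim s^{d-k}(1+|x-y_n|)^{-3d}.
\]
If $n\notin S$, the phase is \eqref{phase} minus $x\cdot\xi_n$, and the amplitude is smooth at scale $1/s$ in $h_n$. Integration by parts in $h_n$ yields
\[
|T_{s,a}(x)|\lesssim s^{-k}(1+|x-y|/s)^{-3d}.
\]
Each value of $y_n$, respectively $y$, occurs $O(s^{k-d})$ times. In both cases it follows that $|T_s(x)|\lesssim(1+|x|/N)^{-d}$, so $\|T_s\|_2\lesssim N^{d/2}$.

If $n=i_0\notin S$, the $T_s$ have disjoint spectra. Therefore $\|T\|_2\lesssim J\kappa_n^{-1}N^{d/2}$ in all cases. H\"older's inequality bounds $\|T\|_{3/2}$ by a geometric mean of $\|T\|_q$ and $\|T\|_2$, so \eqref{low} extends to $0<q\le1$.

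For every choice of exponents we now have
\[
\frac{\|T\|_p}{\prod_{i<n}\|f_i\|_{p_i}}\gtrsim\frac{J}{\kappa_1\cdots\kappa_n}\ge\sqrt J .
\]
The construction does not depend on the exponents, so Lemma \ref{glue} finishes the proof.
\end{proof}

\section{Counterexamples at a Single Scale}

\begin{proof}[Proof of Theorem \ref{nec}]
Let $d_i=\dim\pi_iV$. Fix $\gamma\in\Gamma\cap\Z^{nd}$ with $\dist(\gamma,L)\ge n+2$. For large $N$, put
\[
Z=\gamma+\{z\in\Gamma\cap\Z^{nd}:|z|\le N,\ \dist(z,V)\le1\},\qquad A_i=\pi_iZ .
\]
Then $\#Z\gtrsim N^{\dim V}$. The set $A_i$ lies in a box with $d_i$ sides of length $O(N)$ and the other sides of length $O(1)$, so $\#A_i\lesssim N^{d_i}$.

For $i<n$ there is a finitely supported sequence $b_i$, with $|b_i|=1$ on $A_i$, such that $f_i(x)=\psi(x)\sum_{\nu\in\Z^d}b_i(\nu)e(\nu\cdot x)$ satisfies $\|f_i\|_{X_i}\lesssim N^{\vartheta_id_i}$. If $X_i=W_{p_i}$, take $b_i=1_{A_i}$. If $X_i=L^{p_i}$ with $p_i\ge2$, take random signs on $A_i$ and use Khintchine's inequality. If $p_i<2$, take a smooth bump equal to $1$ on the box. By Poisson summation, the trigonometric polynomial then has $L^1(\mathbb T^d)$ norm $O(1)$ and supremum $O(N^{d_i})$.

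Let $\varphi$ be smooth, equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. For signs $\varepsilon(\nu)$, define
\[
m^N(\xi)=\sum_{z\in Z}\varepsilon(z_n)\prod_{i<n}\overline{b_i(z_i)}\,\varphi(\xi_i-z_i).
\]
This symbol has bounded derivatives and is supported where $\dist(\xi,L)\simeq1$, so it satisfies \eqref{mik} uniformly in $N$. With $r(\nu)=\#\{z\in Z:z_n=\nu\}$, we have
\[
T_{m^N}(f_1,\dots,f_{n-1})(x)=\psi(x)^{n-1}\sum_{\nu\in A_n}\varepsilon(\nu)\,r(\nu)\,e(-\nu\cdot x).
\]
If $p\le2$, Khintchine's inequality gives signs for which the $L^p$ norm is $\gtrsim\|r\|_{\ell^2}\ge\#Z/(\#A_n)^{1/2}$. If $p>2$, take $\varepsilon=1$. The modulus is then $\gtrsim\#Z$ on a small multiple of the dual box, which has measure $\simeq N^{-d_n}$.

In both cases the $L^p$ norm is $\gtrsim N^{\dim V-\vartheta_nd_n}$. The ratio of the two sides of \eqref{est} is therefore $\gtrsim N^{\dim V-\sum\vartheta_id_i}$, which tends to infinity. Apply Lemma \ref{glue}.
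\end{proof}

\section{Time-Frequency Definitions and Discretization}

From now on we assume \eqref{cond}, and $|\cdot|$ and $\dist$ refer to the maximum norm. Call $i$ a \emph{Wiener index} if $i<n$ and $X_i=W_{p_i}$, and a \emph{Lebesgue index} otherwise. Only finitely many tuples of dimensions occur in \eqref{cond}. We may therefore choose $0<\theta_i<\tau_i<\vartheta_i$, with $\tau_i>1/2$ for Wiener indices, such that
\begin{equation}\label{bl}
\dim V\le\sum_i\theta_i\dim\pi_iV\qquad\text{for all subspaces }V\subset L .
\end{equation}
Put $1/p_n=\max(0,1-1/p)$. Since $1/p_i<1-\tau_i$ for all $i$, we may also choose $u_i,\beta_i$ with
\[
1/p_i<1/u_i<\beta_i<1-\tau_i\qquad(1\le i\le n).
\]
Fix an integer $D>d(nu_n+2)$. Implicit constants may depend on all these parameters and on $L$. We write $M$ for the Hardy--Littlewood maximal operator.

\begin{definition}
For a dyadic cube $I\subset\R^d$ with center $c_I$, let $r_I$ be the reciprocal of its side length, and put
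\[
\chi_I(x)=\big(1+r_I^2\|x-c_I\|_{\ell^2}^2\big)^{-D},\qquad\avg gI=\frac1{|I|}\int g\chi_I .
\]
A tile is a pair $P=(I,\eta)$ with $\eta\in r_I\Z^d$. We write $I_P=I$ and $\omega_P=\{\xi:|\xi-\eta|\le r_I\}$. A wave packet on $P$ is a function $\varphi$ with $\supp\hat\varphi\subset\omega_P$ and $|\varphi|\le|I|^{-1}\chi_I^2$. We let $F_f(P)$ be the supremum of $|\langle f,\varphi\rangle|$ over all wave packets on $P$.
\end{definition}

If $I\subset J$, then $\chi_I\lesssim\chi_J$. Since $1/\chi_J$ is a polynomial, every wave packet $\varphi$ on $P=(I,\eta)$ satisfies
\begin{equation}\label{loc}
\supp\widehat{\varphi/\chi_J}\subset\omega_P,\qquad|\varphi/\chi_J|\lesssim|I|^{-1}\chi_I .
\end{equation}

\begin{definition}
Let $K=100n^2d$. A multi-tile is a pair $\vec P=(I,\vec\eta)$ with $\vec\eta\in(r_I\Z^d)^n$ and
\[
\dist(\vec\eta,\Gamma)\le r_I,\qquad7n\,r_I\le\dist(\vec\eta,L)\le Kr_I .
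\]
Its components are the tiles $P_i=(I,\eta_i)$. We fix $v_{\vec P}\in L$ with $|\vec\eta-v_{\vec P}|\le Kr_I$. For a set $\mathbb Q$ of multi-tiles, put
\[
\Sigma_{\mathbb Q}(f_1,\dots,f_n)=\sum_{\vec P\in\mathbb Q}|I|\prod_{i=1}^nF_{f_i}(P_i).
\]
\end{definition}

\begin{lemma}\label{disc}
Let $m\in\mathcal M_L$, let $f_1,\dots,f_{n-1}$ be Schwartz, and let $f_n$ be bounded with compact support. Then $|\int T_m(f_1,\dots,f_{n-1})f_n|\lesssim\sup\Sigma_{\mathbb Q}(f_1,\dots,f_n)$, with the supremum over finite sets $\mathbb Q$.
\end{lemma}

\begin{proof}
Write $m=\sum_{r\in2^{\Z}}m_r$, where $\partial^\alpha m_r=O(r^{-|\alpha|})$ and $(7n+1)r\le\dist(\xi,L)\le(K-1)r$ on $\supp m_r$. Take a smooth partition of unity $\sum_{\nu\in\Z^d}\phi(\cdot-\nu)=1$ with $\supp\phi\subset[-1,1]^d$. Let $f_i^{\eta}$ have Fourier transform $\phi((\cdot-\eta)/r)\hat f_i$. The form is the sum, over $r$ and $\vec\eta\in(r\Z^d)^n$, of
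\[
\int_\Gamma m_r\prod_i\widehat{f_i^{\eta_i}}(\xi_i)\,d\xi=\iint k(y)\,f_n^{\eta_n}(x)\prod_{i<n}f_i^{\eta_i}(x-y_i)\,dy\,dx .
\]
Here $\hat k$ is $m_r$ times a cutoff at scale $r$ near $\vec\eta$, so $|k(y)|\lesssim_jr^{(n-1)d}(1+r|y|)^{-j}$ for all $j$. The term vanishes unless $(I,\vec\eta)$ is a multi-tile for the cubes $I$ with $r_I=r$. For such $I$ we have $|f_i^{\eta_i}(z)|\lesssim(1+r|z-c_I|)^{4D}F_{f_i}(I,\eta_i)$. Split the $x$-integral into these cubes.
\end{proof}

\section{Sizes and Energies}

In \S5 and \S7 we fix a dyadic cube $Q$ and a finite family $\mathcal F$ of dyadic subcubes of $Q$. All tiles, multi-tiles and tops have their cubes in $\mathcal F$. In this section $f$ is a bounded function, $F=F_f$, and $A\ge10$ is a constant on which implicit constants may depend.

\begin{definition}
A top is a pair $t=(J_t,\zeta_t)\in\mathcal F\times\R^d$. Its tree of aperture $A$, and the lacunary part of that tree, are
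\[
\mathsf T_A(t)=\{(I,\eta):I\subset J_t,\ |\eta-\zeta_t|\le Ar_I\},\qquad
\mathsf T_A^\circ(t)=\{(I,\eta)\in\mathsf T_A(t):|\eta-\zeta_t|\ge6r_I\}.
\]
For a finite set $\mathbb P$ of tiles, let
\[
\size_A(\mathbb P)=\sup_t\Big(\frac1{|J_t|}\sum_{P\in\mathbb P\cap\mathsf T_A^\circ(t)}|I_P|F(P)^2\Big)^{1/2}.
\]
\end{definition}

Each tile lies in the lacunary part of a tree with the same cube. Hence $F(P)\le\size_A(\mathbb P)$ for all $P\in\mathbb P$. We need the John--Nirenberg inequality in the following standard form.

\begin{lemma}\label{jn}
Let $a_I\ge0$ for $I\in\mathcal F$, and put $h_J=\sum_{I\subset J}a_I1_I$. Suppose that $\int h_J^s\le B^s|J|$ for some $s>0$ and all $J\in\mathcal F$. Then $\int h_J^q\lesssim_{s,q}B^q|J|$ for all $0<q<\infty$ and all dyadic $J$.
\end{lemma}

\begin{proof}
The hypothesis extends to all dyadic $J$ by passing to the maximal cubes of $\mathcal F$ inside $J$. For large $C$, the maximal $J'\subset J$ with $\sum_{J'\subset I\subset J}a_I>CB$ have total measure at most $|J|/2$, and $h_J\le CB+\sum h_{J'}$. Iteration gives $|\{h_J>jCB\}|\le2^{-j}|J|$.
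\end{proof}

\subsection{Size Estimate}

\begin{lemma}\label{sz}
For $1<u\le2$ we have $\size_A(\mathbb P)\lesssim_u\sup_{J\in\mathcal F}\avg{|f|^u}J^{1/u}$.
\end{lemma}

\begin{proof}
Fix $\zeta$. For $r\in2^{\Z}$, let $\Delta_r$ be a smooth Littlewood--Paley projection centered at $\zeta$, with symbol $1$ on $\{5r\le|\xi-\zeta|\le(A+1)r\}$. If $P=(I,\eta)\in\mathsf T_A^\circ(J,\zeta)$, then \eqref{loc} gives $F(P)\lesssim\inf_IM\Delta_{r_I}(f\chi_J)$. The tree has $O(1)$ tiles over each cube. By the Fefferman--Stein and Littlewood--Paley inequalities,
\[
\Big\|\Big(\sum_{P\in\mathsf T_A^\circ(J,\zeta)}F(P)^21_{I_P}\Big)^{1/2}\Big\|_u^u\lesssim\|f\chi_J\|_u^u\le|J|\avg{|f|^u}J .
\]
Apply Lemma \ref{jn} with $s=u/2$ and $q=1$.
\end{proof}

\subsection{Energy Estimate}

\begin{lemma}\label{en}
Suppose that $\size_A(\mathbb P)\le2\lambda$. There is a finite family $\mathcal T$ of tops such that $\mathbb P\setminus\bigcup_{t\in\mathcal T}\mathsf T_A(t)$ has size at most $\lambda$ and, for every $J\in\mathcal F$,
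\[
\frac1{|J|}\sum_{t\in\mathcal T:\ J_t\subset J}|J_t|\lesssim\min\big(\lambda^{-2}\avg{|f|^2}J,\ \lambda^{-1}\|\hat f\|_1\big).
\]
The second entry is omitted if $\hat f\notin L^1$.
\end{lemma}

\begin{proof}
We run the following selection for each of the $2d$ signed coordinate vectors $\mathbf e$ in turn. For a top $t$, let $S_t$ be the set of remaining tiles $(I,\eta)\in\mathsf T_A(t)$ with $(\eta-\zeta_t)\cdot\mathbf e\ge6r_I$. Among the tops with
\[
\sum_{P\in S_t}|I_P|F(P)^2\ge\lambda^2|J_t|/(2d),
\]
which form a compact set, choose one with $\zeta_t\cdot\mathbf e$ maximal. Record $t$ and $S_t$, delete all of $\mathsf T_A(t)$, and repeat while such tops exist. After the $2d$ rounds, the remaining tiles have size at most $\lambda$. It suffices to estimate the tops from a single round.

We claim that if $P=(I,\eta)\in S_t$ and $P'=(I',\eta')\in S_{t'}$, then
\begin{equation}\label{sep}
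r_{I'}\ge Ar_I\ \text{ and }\ |\eta-\eta'|\le4r_{I'}\quad\Longrightarrow\quad I'\cap J_t=\emptyset .
\end{equation}
Indeed, $|\zeta_t-\eta'|\le5r_{I'}$, so $\zeta_t\cdot\mathbf e>\zeta_{t'}\cdot\mathbf e$ and $t$ was selected before $t'$. Since $P'$ was not deleted at that step, $I'\not\subset J_t$. As $I'$ is smaller than $J_t$, the two cubes are disjoint. It follows from \eqref{sep} that the boxes $I_P\times2\omega_P$ of the recorded tiles have bounded overlap.

Fix $J$. In what follows we sum only over the selected $t$ with $J_t\subset J$, and over $P\in S_t$. Put $U=\sum|J_t|$ and $\mathcal E=\sum|I_P|F(P)^2$, so that $\lambda^2U\lesssim\mathcal E$.

We have $F(P)\le2\lambda$ and $F(P)\lesssim\int_{\omega_P}|\hat f|$. As in \cite{K1}, bounded overlap gives
\[
\mathcal E\lesssim\lambda\sum_P\iint_{I_P\times\omega_P}|\hat f(\xi)|\,d\xi\,dx\lesssim\lambda|J|\,\|\hat f\|_1 .
\]
This proves the second bound.

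For the first bound, choose wave packets with $\langle f,\varphi_P\rangle\ge F(P)/2$, and put $G=\sum|I_P|F(P)\varphi_P/\chi_J$. Then $\mathcal E\le2\|f\chi_J\|_2\|G\|_2$. By \eqref{loc} and the estimate $\int\chi_I\chi_{I'}\lesssim\int_{I'}\chi_I$, valid for $r_{I'}\ge r_I$,
\[
\|G\|_2^2\lesssim\sum_{r_{I'}\ge r_I,\ \omega_P\cap\omega_{P'}\ne\emptyset}F(P)F(P')\int_{I'}\chi_I .
\]
The pairs with $r_{I'}<Ar_I$ contribute $O(\mathcal E)$ by Schur's test. For the other pairs, fix $P\in S_t$. The cubes $I'$ avoid $J_t$ by \eqref{sep}, and they have bounded overlap because $\eta\in2\omega_{P'}$. So these pairs contribute at most a constant times
\[
\lambda^2\sum_t\sum_{P\in S_t}\int_{\R^d\setminus J_t}\chi_{I_P}\lesssim\lambda^2U\lesssim\mathcal E .
\]
Hence $\mathcal E\lesssim\|f\chi_J\|_2^2\le|J|\avg{|f|^2}J$.
\end{proof}

\subsection{Levels}

\begin{definition}
A block for a Lebesgue index is a function $f$ with $|f|\le1_E$ for a measurable set $E$; its density is $g=1_E$. A block for a Wiener index is a function $f$ with $\|\hat f\|_1\le1$; its density is $g=|f|^2$.
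\end{definition}

\begin{prop}\label{lev}
Let $f$ be a block for the index $i$, with density $g$, and put $b=\sup_{J\in\mathcal F}\avg gJ^{\beta_i}$. Any finite set of tiles with $F(P)>0$ splits into levels $\mathbb P^\lambda$, where $\lambda\in2^{\Z}$ and $\lambda\lesssim b$, with the following properties.
\begin{itemize}
\item[(a)] $\size_A(\mathbb P^\lambda)\le2\lambda$.
\item[(b)] $\mathbb P^\lambda\subset\bigcup_{t\in\mathcal T^\lambda}\mathsf T_A(t)$ for a finite family $\mathcal T^\lambda$ of tops. For every $q<\infty$, the counting function $\mathcal N^\lambda=\sum_{t\in\mathcal T^\lambda}1_{J_t}$ satisfies
\[
\|\mathcal N^\lambda\|_q\lesssim_q|Q|^{1/q}(b/\lambda)^{1/\tau_i}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma \ref{en} with $\lambda$ decreasing through the powers of two, starting just below the size of the whole set. Let $\mathbb P^\lambda$ be the set of tiles deleted at stage $\lambda$. Write $\tau=\tau_i$, $\beta=\beta_i$ and $\sigma=\sup_J\avg gJ\lesssim1$. Put $C_\lambda=\sigma\lambda^{-2}$ for a Lebesgue index and $C_\lambda=\min(\sigma\lambda^{-2},\lambda^{-1})$ for a Wiener index. By Lemmas \ref{en} and \ref{jn}, it suffices to show that $\lambda\lesssim\sigma^\beta$ and $\lambda C_\lambda^\tau\lesssim\sigma^\beta$.

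For a Lebesgue index, $\tau<1/2$ and Lemma \ref{sz} gives $\lambda\lesssim\sigma^{1/u}$. Thus $\lambda C_\lambda^\tau\lesssim\sigma^{\tau+(1-2\tau)/u}$. Both exponents exceed $\beta$ when $u$ is close to $1$.

For a Wiener index, $\tau>1/2$ and Lemma \ref{sz} gives $\lambda\lesssim\sigma^{1/2}\lesssim\sigma^\beta$. Moreover,
\[
\lambda C_\lambda^\tau\le\lambda(\sigma\lambda^{-2})^{1-\tau}\lambda^{-(2\tau-1)}=\sigma^{1-\tau}\lesssim\sigma^\beta .\qedhere
\]
\end{proof}

\section{A Brascamp--Lieb Count at All Scales}

We use the following theorem of Bennett, Carbery, Christ, and Tao \cite{BCCT}; see also \cite{Mal}. Let $\ell_i:E\to E_i$ be surjective linear maps of finite-dimensional Euclidean spaces, and let $0<\theta_i\le1$. Suppose that $\dim V\le\sum_i\theta_i\dim\ell_iV$ for all subspaces $V\subset E$. Then, for measurable $g_i\ge0$,
\[
\int_E\prod_ig_i(\ell_iv)^{\theta_i}\,dv\lesssim\prod_i\Big(\sum_R\sup_Rg_i\Big)^{\theta_i},
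\]
where $R$ runs over a tiling of $E_i$ by unit cubes.

By \eqref{bl}, this applies to the maps $\pi_i:L\to\pi_iL$. Take for $g_i$ the indicators of bounded neighborhoods of finite sets, and rescale. For finite $A_i\subset r\Z^d$ we obtain
\begin{equation}\label{one}
\#\{z\in A_1\times\dots\times A_n:\dist(z,L)\le Cr\}\lesssim_C\prod_i(\#A_i)^{\theta_i}.
\end{equation}

Next, suppose that $\sum_{i\in S}\theta_i<1$. Applying \eqref{bl} to lines shows that no nonzero $v\in L$ is supported in $S$. So $\max_{i\notin S}|v_i|$ is a norm on $L$. There are finitely many such $S$, and hence there is $c_0\in(0,1]$ such that
\begin{equation}\label{spread}
\sum_{i\in S(v)}\theta_i\ge1\quad\text{for all }0\ne v\in L,\qquad\text{where }S(v)=\{i:|v_i|\ge c_0|v|\}.
\end{equation}

Given finite sets $\Xi_1,\dots,\Xi_n\subset\R^d$, we say that $v\in L$ is \emph{$t$-incident} if $\dist(v_i,\Xi_i)\le t$ for all $i$.

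\begin{lemma}\label{count}
Let $H,C\ge1$ and $\Theta=\prod_i(\#\Xi_i)^{\theta_i}$.
\begin{itemize}
\item[(a)] Call a pair $(r,z)$, with $r\in2^{\Z}$ and $z\in(r\Z^d)^n$, branching if there are $Hr$-incident points $v,v'\in L$ within $Cr$ of $z$ such that $|v-v'|\ge3Hr/c_0$. The number of branching pairs is $O_{H,C}(\Theta)$.
\item[(b)] Let $v^1,\dots,v^l\in L$ and $r_1,\dots,r_l\in2^{\Z}$. Suppose that $v^j$ is $Hr_j$-incident and that $|v^j-v^{j'}|\ge6Hc_0^{-1}\max(r_j,r_{j'})$ for $j\ne j'$. Then $l\lesssim_H\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that no $\Xi_i$ is empty. Enumerate a finite set \emph{greedily} by choosing at each step a point farthest from those already chosen. Let $\delta_j$ be that distance for the $j$th point, with $\delta_1=\infty$. The $\delta_j$ are non-increasing. The points with $\delta_j\ge t$ are $t$-separated, and every point of the set is at distance less than $t$ from one of them.

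(a) Put $C'=C+H$. Let $A_i(r)$ be the set of points of $r\Z^d$ within $C'r$ of $\Xi_i$. Let $B_i(r)$ be the set of points of $r\Z^d$ whose closed $C'r$-ball contains two points of $\Xi_i$ at distance at least $r$. Clearly $\#A_i(r)\lesssim\#\Xi_i$. We claim that
\begin{equation}\label{split}
\sum_r\#B_i(r)\lesssim\#\Xi_i .
\end{equation}
A similar count of splitting scales appears in Bourgain's multi-frequency argument \cite{Bo}.

Enumerate $\Xi_i$ greedily, and let $\eta\in B_i(r)$. The two points near $\eta$ are at distance less than $r/2$ from two distinct points with $\delta_j\ge r/2$. The later of these lies within $(C'+1)r$ of $\eta$ and has $r/2\le\delta_j\le(2C'+1)r$. Each $j$ accounts for only $O(1)$ pairs $(r,\eta)$ in this way, which proves \eqref{split}.

If $(r,z)$ is branching, then $z_i\in A_i(r)$ for all $i$. For $i\in S(v-v')$ we have $|v_i-v_i'|\ge3Hr$, and so $z_i\in B_i(r)$. By \eqref{one} and \eqref{spread}, the number of branching pairs is at most a constant times
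\[
\sum_{S:\ \sum_{i\in S}\theta_i\ge1}\ \prod_{i\notin S}(\#\Xi_i)^{\theta_i}\sum_r\prod_{i\in S}(\#B_i(r))^{\theta_i}.
\]
H\"older's inequality in $r$ and \eqref{split} bound this by $O(\Theta)$.

(b) Enumerate the $v^j$ greedily. For $j\ge2$, take $j'<j$ with $|v^j-v^{j'}|=\delta_j$. Choose $r\in2^{\Z}$ with $3Hr/c_0\le\delta_j<6Hr/c_0$. Then $r\ge\max(r_j,r_{j'})$, so both points are $Hr$-incident. If $z$ is a point of $(r\Z^d)^n$ nearest to $v^j$, then $(r,z)$ is branching with $C=6H/c_0+1$. The points $v^j$ that share a value of $r$ are $3r$-separated, so they give distinct $z$. Part (a) now gives $l\le1+O(\Theta)$.
\end{proof}

\section{Estimates for the Localized Model}

\begin{prop}\label{local}
For $1\le i\le n$, let $f_i$ be a block for the index $i$, with density $g_i$, and put $b_i=\sup_{J\in\mathcal F}\avg{g_i}J^{\beta_i}$. Every finite set $\mathbb Q$ of multi-tiles with cubes in $\mathcal F$ satisfies
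\[
\Sigma_{\mathbb Q}(f_1,\dots,f_n)\lesssim|Q|\prod_ib_i .
\]
\end{prop}

\begin{proof}
Write $F_i=F_{f_i}$, and discard the multi-tiles for which some $F_i(P_i)$ vanishes. Fix the constants
\[
H_1=K+10,\qquad A=K+3H_1/c_0,\qquad H_2=K+A,\qquad R=6H_2/c_0 .
\]
For each $i$, apply Proposition \ref{lev} twice to the $i$th components of $\mathbb Q$. The application with aperture $A$ gives levels $\lambda_i$ and counting functions $\mathcal N_i^{\lambda_i}$. The application with aperture $10$ gives levels $\mu_i$ and counting functions $\tilde{\mathcal N}_i^{\mu_i}$. The second decomposition will handle the multi-tiles that lie outside the aperture controlled by the first.

Let $\Xi_i^{\lambda_i}(x)$ and $\tilde\Xi_i^{\mu_i}(x)$ be the sets of frequencies $\zeta_t$ of the corresponding tops with $x\in J_t$. Suppose that $\vec P=(I,\vec\eta)$ has levels $\vec\lambda$ and $\vec\mu$, and that $x\in I$. Then $v_{\vec P}$ is $H_2r_I$-incident to the sets $\Xi_i^{\lambda_i}(x)$ and $H_1r_I$-incident to the sets $\tilde\Xi_i^{\mu_i}(x)$.

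\medskip\noindent\emph{Tree selection.}
Fix $\vec\lambda$ and consider the multi-tiles with these levels. Choose one with the largest cube, call that cube $J_{\mathbf T}$, and call its point in $L$ $v^{\mathbf T}$. Put $r_{\mathbf T}=r_{J_{\mathbf T}}$. Let $\mathbf T$ consist of all remaining $\vec P$ with $I\subset J_{\mathbf T}$ and $|v_{\vec P}-v^{\mathbf T}|\le Rr_I$. Remove $\mathbf T$ and repeat. Each $\mathbf T$ has $O(1)$ multi-tiles over any given cube.

If $\mathbf T\ne\mathbf T'$ and $J_{\mathbf T}\cap J_{\mathbf T'}\ne\emptyset$, then $|v^{\mathbf T}-v^{\mathbf T'}|>R\max(r_{\mathbf T},r_{\mathbf T'})$. So Lemma \ref{count}(b) applies at each $x$ with $H=H_2$. Together with H\"older's inequality and Proposition \ref{lev}, it gives
\begin{equation}\label{tops}
\sum_{\mathbf T}|J_{\mathbf T}|\lesssim\int_Q\prod_i(\mathcal N_i^{\lambda_i})^{\theta_i}\lesssim|Q|\prod_i(b_i/\lambda_i)^{\theta_i/\tau_i}.
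\end{equation}
Call $\vec P\in\mathbf T$ \emph{inner} if $r_I\le H_2r_{\mathbf T}$ or $|\vec\eta-v^{\mathbf T}|\le Ar_I$, and \emph{outer} otherwise.

\medskip\noindent\emph{Inner multi-tiles.}
The condition $r_I\le H_2r_{\mathbf T}$ allows only $O(1)$ scales. Since $F_i(P_i)\le2\lambda_i$, these multi-tiles contribute $O(|J_{\mathbf T}|\prod\lambda_i)$.

Now let $|\vec\eta-v^{\mathbf T}|\le Ar_I$, and take $\xi\in\Gamma$ with $|\xi-\vec\eta|\le r_I$. The vector $\xi-v^{\mathbf T}$ has norm at least $(7n-1)r_I$, and its components sum to zero. Hence at least two of its components have norm at least $7r_I$. For these two indices, $P_i\in\mathsf T_A^\circ(J_{\mathbf T},v_i^{\mathbf T})$.

Sort the multi-tiles according to such a pair of indices. Use Cauchy--Schwarz and the size bound for the pair, and use $F_i(P_i)\le2\lambda_i$ for the other indices. The contribution is again $O(|J_{\mathbf T}|\prod\lambda_i)$. By \eqref{tops} and $\theta_i<\tau_i$, all the inner multi-tiles together contribute at most a constant times
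\[
|Q|\prod_i\sum_{\lambda_i\lesssim b_i}\lambda_i(b_i/\lambda_i)^{\theta_i/\tau_i}\lesssim|Q|\prod_ib_i .
\]

\medskip\noindent\emph{Outer multi-tiles.}
Fix both $\vec\lambda$ and $\vec\mu$, and put $\nu_i=\min(\lambda_i,\mu_i)$. Let $\vec P\in\mathbf T$ be outer with these levels, and let $x\in I$. Since $H_2r_{\mathbf T}<r_I$, both $v_{\vec P}$ and $v^{\mathbf T}$ are $H_1r_I$-incident to the sets $\Xi_i^{\lambda_i}(x)\cup\tilde\Xi_i^{\mu_i}(x)$. Both lie within $(K+R)r_I$ of $\vec\eta$, and
\[
|v_{\vec P}-v^{\mathbf T}|\ge(A-K)r_I=3H_1r_I/c_0 .
\]
So $(r_I,\vec\eta)$ is a branching pair for these sets. Given $x$, this pair determines $\vec P$. By Lemma \ref{count}(a), the outer multi-tiles with these levels, taken over all $\mathbf T$, satisfy
\[
\sum|I|\lesssim\int_Q\prod_i\big(\mathcal N_i^{\lambda_i}+\tilde{\mathcal N}_i^{\mu_i}\big)^{\theta_i}\lesssim|Q|\prod_i(b_i/\nu_i)^{\theta_i/\tau_i}.
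\]
They also satisfy $F_i(P_i)\le2\nu_i$. Each value of $\nu_i$ arises from $O(1+|\log(b_i/\nu_i)|)$ pairs $(\lambda_i,\mu_i)$. Summing over all levels again gives $O(|Q|\prod b_i)$.
\end{proof}

\section{$L^p$ and Mixed Estimates for $T_m$}

\begin{proof}[Proof of Theorem \ref{suf}]
Let $f_i$ be Schwartz with $\|f_i\|_{X_i}=1$ for $i<n$. Let $f_n\ne0$ be bounded with compact support, and write $T=T_m(f_1,\dots,f_{n-1})$.

\medskip\noindent\emph{Decomposition into blocks.}
We write $f_i=\sum_{j\in\Z}2^jf_{i,j}$, where $f_{i,j}$ is a block with density $g_{i,j}\le1$, and we put $w_i=\sum_j2^{ju_i}g_{i,j}$. For a Lebesgue index, let $2^jf_{i,j}$ be the restriction of $f_i$ to $E_j=\{2^{j-1}<|f_i|\le2^j\}$, and let $g_{i,j}=1_{E_j}$. Then $w_i\simeq|f_i|^{u_i}$.

For a Wiener index, let $2^j\hat f_{i,j}$ be the restriction of $\hat f_i$ to $E_j=\{2^{j-1}<|\hat f_i|^{1-p_i'}\le2^j\}$. Then $\|\hat f_{i,j}\|_1\le\int_{E_j}|\hat f_i|^{p_i'}\le1$. By Plancherel's theorem,
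\[
2^{jp_i}\|g_{i,j}\|_1=2^{j(p_i-2)}\int_{E_j}|\hat f_i|^2\lesssim\int_{E_j}|\hat f_i|^{p_i'} .
\]
With $q=p_i/u_i>1$, we have
\[
w_i^q\le q\sum_j2^{ju_i}g_{i,j}\Big(\sum_{l\le j}2^{lu_i}g_{i,l}\Big)^{q-1}\lesssim\sum_j2^{jp_i}g_{i,j}.
\]
So $\|w_i\|_{p_i/u_i}\lesssim1$ for every $i<n$, of either kind. By the maximal theorem and H\"older's inequality,
\[
G=\prod_{i<n}(Mw_i)^{1/u_i}\quad\text{satisfies}\quad\|G\|_p\lesssim1 .
\]

Let $a_i(I)=\avg{w_i}I^{1/u_i}$. Given $\mathcal F$, put $a=\sup_{J\in\mathcal F}a_i(J)$. Since $u_i\beta_i>1$,
\[
\sum_j2^j\sup_{J\in\mathcal F}\avg{g_{i,j}}J^{\beta_i}\lesssim\sum_j2^j\min\big(1,2^{-j}a\big)^{u_i\beta_i}\lesssim a .
\]
The map $f\mapsto F_f$ is sublinear. Therefore Proposition \ref{local} gives, for multi-tiles with cubes in $\mathcal F$,
\begin{equation}\label{gen}
\Sigma_{\mathbb Q}(f_1,\dots,f_n)\lesssim|Q|\prod_i\sup_{J\in\mathcal F}a_i(J).
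\end{equation}

\medskip\noindent\emph{Stopping time.}
Let $\mathbb Q$ be any finite set of multi-tiles. Its maximal cubes are the initial stopping cubes. The children of a stopping cube $Q$ are the maximal dyadic cubes $I\subset Q$ with $a_i(I)>C_0a_i(Q)$ for some $i$. For $I\subset Q$ we have
\[
\avg{w_i}I\lesssim\inf_IM(w_i1_{3Q})+\avg{w_i}Q .
\]
By the weak $(1,1)$ inequality, the children have total measure at most $|Q|/2$ if $C_0$ is large. Consequently the family $\mathcal S$ of all stopping cubes satisfies
\begin{equation}\label{sparse}
\sum_{Q\in\mathcal S}|Q|\inf_Q\Psi\le2\int\Psi\qquad\text{for every }\Psi\ge0 .
\end{equation}
Apply \eqref{gen} to the multi-tiles whose cube lies in $Q$ but in none of its children, and sum over $Q$. We obtain
\begin{equation}\label{dom}
\Sigma_{\mathbb Q}(f_1,\dots,f_n)\lesssim\sum_{Q\in\mathcal S}|Q|\,\varpi(Q)\,a_n(Q),\qquad\varpi(Q)=\prod_{i<n}a_i(Q).
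\end{equation}
We also have $\avg{w_i}Q\lesssim(1+r_Q|y-c_Q|)^dMw_i(y)$ for all $y$, and hence
\begin{equation}\label{tail}
\varpi(Q)\lesssim(1+r_Q|y-c_Q|)^{dn}G(y).
\end{equation}

\medskip\noindent\emph{The case $p>1$.}
Here $u_n<p'$. By Lemma \ref{disc} and \eqref{sparse}--\eqref{tail},
\[
\Big|\int Tf_n\Big|\lesssim\int G\,(Mw_n)^{1/u_n}\lesssim\|f_n\|_{p'} .
\]
Thus $\|T\|_p\lesssim1$.

\medskip\noindent\emph{The case $p\le1$.}
Let $B$ be a ball. Since $G$ is bounded below on $B$, we may take $f_n$ with $|f_n|\le G^{p-1}1_B$ and $Tf_n=|T|G^{p-1}1_B$. By \eqref{tail},
\[
w_n(y)\lesssim\varpi(Q)^{(p-1)u_n}(1+r_Q|y-c_Q|)^{dnu_n}.
\]
The choice of $D$ then gives $a_n(Q)\lesssim\varpi(Q)^{p-1}$. Hence $\varpi(Q)a_n(Q)\lesssim\varpi(Q)^p\lesssim\inf_QG^p$. Lemma \ref{disc}, \eqref{sparse} and \eqref{dom} yield $\int_B|T|G^{p-1}\lesssim\int G^p$, uniformly in $B$. Finally, by H\"older's inequality,
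\[
\int|T|^p\le\Big(\int|T|G^{p-1}\Big)^p\Big(\int G^p\Big)^{1-p}\lesssim\int G^p\lesssim1 .\qedhere
\]
\end{proof}

\end{document}
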